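\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\VV}{\mathbb V}
\newcommand{\WW}{\mathbb W}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ol}{\overline}
\newcommand{\Orth}{\mathrm O}
\newcommand{\Ost}{\widetilde{\mathrm O}^+}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
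\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\HL}{HL}

\begin{document}

\title{The Kodaira dimension of Hodge loci and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that all but finitely many positive-dimensional components of the
Hodge locus of a polarised integral variation of Hodge structure are of
general type, provided that the monodromy group is simple and the period map
has discrete fibres. This follows from a theorem that needs neither
hypothesis: every variety mapping to the base is fibred over a variety of
general type, and only finitely many monodromy groups occur on the fibres.
We apply this to Noether-Lefschetz loci of surfaces in $\PP^3$, and we show
that the canonical volume of a stable orthogonal modular variety is
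asymptotically given by its Hirzebruch-Mumford volume.
\end{abstract}

\section{Introduction}\label{sec_intro}

Moduli spaces defined by a lattice tend to be of general type once the
discriminant of the lattice is large. This is so for the moduli space
$\cF_{2d}$ of K3 surfaces of degree $2d$ when $d>61$, by Gritsenko, Hulek
and Sankaran \cite{GHS2}, and for the divisors of special cubic fourfolds of
large discriminant, by Tanimoto and V\'arilly-Alvarado \cite{TV}. The
formula of \cite{GHS1} for the Hirzebruch-Mumford volume was designed for
results of this kind: it measures the obstruction to extending
pluricanonical forms over the branch divisor (see \cite{GHS3}). With its
help Ma \cite{Ma} showed that the modular variety
$$
\cF_L=\Ost(L)\backslash\cD_L
$$
is of general type for all but finitely many even lattices $L$ of signature
$(2,n)$ with $n\ge9$.

These varieties arise as Hodge loci: they parametrise the members of a fixed
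family of Hodge structures that carry extra Hodge classes. It is natural to
ask whether the same behaviour occurs in every family, for instance for the
components of the Noether-Lefschetz locus of quintic surfaces. In that case
the period domain is not Hermitian and the loci are not locally symmetric, so
there are no liftings, no Borcherds products and no volume formula. By Zuo
\cite{Zu} the loci are of log general type, but so are many unirational
moduli spaces. Brunebarbe \cite{Br}, following Mumford \cite{Mu}, Nadel
\cite{Na} and Abramovich and V\'arilly-Alvarado \cite{AV}, proved that they
become of general type after adding a full level structure of high prime
level. We are interested in the loci themselves.

Let $\VV$ be a polarised integral variation of Hodge structure on a smooth
variety $S$. If $Y$ is a variety mapping to $S$, we write $H_Y$ for the
connected algebraic monodromy group of $\VV$ on $Y$. Our main result
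(Theorem~\ref{thm_main}) is the following.
\begin{quote}\sl
There is a finite set $\cN$ of semisimple groups, depending only on
$(S,\VV)$, such that every variety $Y$ mapping to $S$ admits a rational
fibration $Y\dashrightarrow Y_0$ whose base is of general type (or a point)
and whose general fibre has monodromy group in $\cN$, up to conjugation by
$\pi_1(S)$.
\end{quote}
The monodromy group of the fibre is normal in $H_Y$. So if the period map is
generically finite on $Y$, then $Y$ is of general type unless $H_Y$ has a
factor from a finite list. This answers the question above
(Theorem~\ref{thm_hodge}).
\begin{quote}\sl
If $H_S$ is $\QQ$-simple and the period map has discrete fibres, then all
but finitely many positive-dimensional components of the Hodge locus are of
general type.
\end{quote}
Moreover, outside a fixed proper closed subset of $S$, all subvarieties of
the Hodge locus are of general type and its components contain no entire
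curves. This complements the work of Baldi, Klingler and Ullmo \cite{BKU1}.
They show, under a simplicity assumption, that in level at least three the
Hodge locus has only finitely many positive-dimensional components. In levels
one and two these components are often dense, and our theorem determines the
Kodaira dimension of almost all of them.

For surfaces of any degree $d\ge4$ in $\PP^3$ we find that the components of
the Noether-Lefschetz locus which are not of general type are not Zariski
dense in the moduli space (Theorem~\ref{thm_NL}). For orthogonal modular
varieties we obtain Ma's finiteness theorem for $\cF_L$ in each dimension
$n\ge3$, in the sharper form
$$
\vol(K_{\cF_L})\sim 2\,n^n\vol_{HM}(\Ost(L))
\qquad\text{as }|\det L|\to\infty
$$
(Theorem~\ref{thm_orth}). Thus the branch divisor, the singularities and the
cusps together are asymptotically negligible.

The proof takes place on finite covers of the ambient variety. A subvariety
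with small monodromy lifts to one of finitely many covers of fixed
$\ell$-power level. These covers are not Galois and may be unramified along
some boundary components, so the arguments used for full level structures do
not apply. However, such components make up only a small proportion of the
boundary, and a dimension count gives sections of the Griffiths bundle that
vanish on them to high order. We restrict these sections to the subvariety and
apply the Arakelov inequality of \cite{Br}. Subvarieties on which the
sections vanish are treated by Noetherian induction.

Several of these ideas have precedents. Non-Galois $\ell$-adic covers and a
compactness argument for subgroups were used by Cadoret and Tamagawa
\cite{CT} when the base is a curve. Valloni \cite{Va} lifted the
Noether-Lefschetz locus of moduli spaces of K3 surfaces to finitely many
covers of general type in order to study rational points. The dimension count
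is modelled on the treatment of the branch divisor in \cite{GHS3} and
\cite{Ma}, with a ratio of degrees in place of a ratio of Hirzebruch-Mumford
volumes, and the Noetherian induction is as in \cite{AV}. For abelian
varieties over curves, uniform bounds for torsion have been proved by Looper
and Yap \cite{LY} by quite different methods. Our argument is not effective.
In particular it says nothing about the finitely many $\cF_{2d}$ left open in
\cite{GHS2}.

In Section~\ref{sec_arakelov} we collect what we need about monodromy and the
Griffiths bundle. In Section~\ref{sec_boundary} we estimate the contribution
of the boundary and prove the main theorem. Section~\ref{sec_applications}
contains the applications.

\section{Monodromy and the Arakelov inequality}\label{sec_arakelov}

Varieties are irreducible and quasi-projective over $\CC$. A variety is of
general type if its smooth projective models are. By a {\em variation\/} we
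mean a polarised variation of pure $\ZZ$-Hodge structure on a smooth variety.

Let $\VV$ be a variation on $S$, with fibre $V_\ZZ$ and monodromy group
$\Gamma\subset\GL(V_\ZZ)$. A {\em variety over\/} $S$ is a variety $Y$ with a
rational map to $S$. We freely replace $Y$ by a smooth open subset on which
the map is defined. Let $H_Y\subset\GL(V_\QQ)$ be the identity component of
the Zariski closure of the image of $\pi_1(Y)$, and let $\fh_Y$ be its Lie
algebra. The group $H_Y$ is defined up to conjugation by $\Gamma$, and it does
not change when $Y$ is shrunk. We say that $\VV$ has {\em maximal
variation\/} on $Y$ if the period map of $Y$ is an immersion at some point.
Algebraic groups and Lie algebras are over $\QQ$ unless we say otherwise.

\begin{theorem}\label{thm_facts}
Let $\VV$ be a variation on $Y$.
\begin{itemize}
\item[{\rm(i)}] The group $H_Y$ is semisimple, and it is a normal subgroup of
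the Mumford-Tate group at a very general point of $Y$.
\item[{\rm(ii)}] A global flat section which is a Hodge class at one point is
a Hodge class everywhere. The group $H_Y$ is trivial if and only if the period
map is constant.
\item[{\rm(iii)}] The period map from $Y$ to the arithmetic quotient of the
period domain is the composite of a dominant morphism of algebraic varieties
and a closed analytic immersion.
\item[{\rm(iv)}] The set of points at which some parallel transport of a given
integral class is a Hodge class is Zariski closed. So is the set of points
with a non-zero integral Hodge class of norm at most a given constant.
\end{itemize}
\end{theorem}
\begin{proof}
Part (i) is due to Deligne and Andr\'e \cite{An}, and (ii) follows from the
theorem of the fixed part \cite[\S7]{Sc}. Part (iii) is
\cite[Theorem 1.1]{BBT} and (iv) is proved in \cite{CDK}.
\end{proof}

The Mumford-Tate group is connected, so by (i) it normalises every connected
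normal subgroup $N$ of $H_Y$. Therefore
\begin{equation}\label{eqn_subhodge}
\Lie N\subset\End(V_\QQ)\quad\text{and}\quad(\Lie N)V_\QQ\subset V_\QQ
\quad\text{are Hodge substructures}
\end{equation}
at very general points of $Y$, and hence by continuity at all points.

Now let $\ol Y$ be smooth and projective, and let $\WW$ be a variation on the
complement of a simple normal crossing divisor. The line bundle
$\bigotimes_p\det F^p$ has a canonical extension to a $\QQ$-line bundle $\cL$
on $\ol Y$, the {\em Griffiths bundle}. It is given by Deligne's extension on
local covers where the monodromy is unipotent, and it commutes with pull-back
by morphisms of such pairs (see \cite[\S2]{Br}). The Hodge norm of a local
generator of $\cL$ and its inverse are bounded by polynomials in the
$|\log|z_i||$, where the $z_i$ are local equations of the boundary components
\cite{CKS}. Let $\omega$ be the curvature form of the Hodge metric on $\cL$.
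It is semipositive, and it is positive where the period map is an immersion.
We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

We denote by $E$ the reduced sum of those boundary components around which
$\WW$ has non-trivial monodromy. The variation extends to $\ol Y\setminus E$
by \cite[\S9]{Gr} (see also \cite[\S4]{Sc}), and this does not change $\cL$.

\begin{theorem}[Arakelov inequality]\label{thm_arakelov}
There is a constant $c>0$, depending only on the Hodge numbers of $\WW$, such
that the following statements hold if $\WW$ has maximal variation.
\begin{itemize}
\item[{\rm(i)}] The bundle $\cL$ is big.
\item[{\rm(ii)}] If $f$ is a non-constant holomorphic map from a disc to
$\ol Y\setminus E$ which meets the locus $\omega>0$, and
$f^*\omega=\lambda\,i\,dz\wedge d\bar z$, then
$dd^c\log\lambda\ge c\,f^*\omega$.
\item[{\rm(iii)}] The class $K_{\ol Y}+E-c\cL$ is pseudo-effective.
\end{itemize}
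\end{theorem}
\begin{proof}
See \cite[Proposition 2.4, Theorem 2.3 and Theorem 1.6]{Br}. We recall why
(iii) holds with a uniform constant. The form $\omega$ has non-positive
bisectional curvature, and its holomorphic sectional curvature is bounded above
by a negative constant that depends only on the period domain \cite{GS},
\cite{Lu}. This gives (ii), and it bounds the Ricci form above by $-c\,\omega$.
Take local coordinates with $E=\{z_1\cdots z_k=0\}$, with Euclidean volume form
$dV$, and a local generator $e$ of $\cL$. Then
$$
\psi=\log\bigl(|z_1\cdots z_k|^2\,\omega^{\dim\ol Y}/dV\bigr)+c\log\|e\|^2
$$
is plurisubharmonic off $E$. By the Schwarz lemma $\omega$ is bounded by a
multiple of the Poincar\'e metric, so $\psi+\varepsilon\log|z_1\cdots z_k|$ is
locally bounded above for every $\varepsilon>0$. Hence $\psi$ extends
plurisubharmonically over $E$. These functions are the local weights of a
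semipositive singular metric on $K_{\ol Y}+E-c\cL$.
\end{proof}

To prove that $K_{\ol Y}$ is big we must therefore show that $E$ is small
compared with $\cL$. It is convenient to do this for a special kind of
variation. We call a variation {\em adjoint\/} if its rational fibre is a
non-zero semisimple Lie algebra $\fa$, and its monodromy group $\Lambda$ is a
subgroup of $\Aut(\fa)$ whose Zariski closure contains the identity component
$\Aut(\fa)^0$. For such a group $\Lambda$,
\begin{equation}\label{eqn_icc}
\text{only }1\in\Aut(\fa\otimes k)\text{ commutes with a finite index
subgroup of }\Lambda,
\end{equation}
for any field $k\supset\QQ$. Indeed, such an element $g$ commutes with
$\Aut(\fa)^0$, so $\ad(gx)=\ad(x)$ and thus $gx=x$ for all $x\in\fa$.

\begin{lemma}\label{lem_descent}
Let $\WW$ be an adjoint variation on $Z$. There are a dense open subset
$U\subset Z$ and a dominant morphism $U\to X$ such that $\WW|_U$ is the
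pull-back of an adjoint variation on $X$ whose period map has finite fibres.
\end{lemma}
\begin{proof}
Let $Z\to Z_1$ be the dominant morphism of Theorem~\ref{thm_facts}(iii). Let
$X$ be the normalisation of $Z_1$ in the algebraic closure of $\CC(Z_1)$ in
$\CC(Z)$. After shrinking $X$, and $Z$ to $U$, we may assume that $X$ is smooth
and that $U\to X$ is smooth and a topological fibre bundle with connected fibre
$\Phi$. Then $\pi_1(\Phi)\to\pi_1(U)\to\pi_1(X)\to1$ is exact. The period map
is constant on $\Phi$, so the image of $\pi_1(\Phi)$ is a finite normal
subgroup of $\Lambda$. It is trivial by (\ref{eqn_icc}). Hence the local system
descends to $X$, with the same monodromy group. The Hodge filtration is
constant along the fibres of the submersion $U\to X$, so it descends too.
Finally, $X\to Z_1$ has finite fibres.
\end{proof}

\section{Estimation of the boundary}\label{sec_boundary}

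We begin by constructing the covers to which all subvarieties with small
monodromy will lift.

\begin{lemma}\label{lem_groups}
Let $\Lambda\subset\Aut(\fa)$ be the monodromy group of an adjoint variation.
Let $F\subset\Lambda\setminus\{1\}$ be a finite set and let $\delta>0$. Then
there are finitely many subgroups $\Lambda_1,\dots,\Lambda_s$ of finite index
in $\Lambda$ such that
\begin{itemize}
\item[{\rm(i)}] each $g\in F$ fixes at most $\delta\,[\Lambda:\Lambda_j]$
points of $\Lambda/\Lambda_j$, for each $j$;
\item[{\rm(ii)}] every subgroup of $\Lambda$ whose Zariski closure contains no
simple factor of $\Aut(\fa)^0$ is contained in some $\Lambda_j$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a prime $\ell$. Let $K$ be the closure of $\Lambda$ in
$\GL(\fa_\ZZ\otimes\ZZ_\ell)$, where $\fa_\ZZ$ is the integral fibre, and let
$K_m\subset K$ be the kernel of reduction modulo $\ell^m$. Every closed
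subgroup $P\subset K$ is an $\ell$-adic Lie subgroup (see \cite{Se}). We regard
$\Lie P$ as a subalgebra of $\fa_\ell=\fa\otimes\QQ_\ell$, identified with its
algebra of derivations. The set of closed subgroups of $K$ is the inverse limit
of the finite sets of subgroups of the $K/K_m$. It is therefore a compact
space, in which the sets $\{P'\,;\,P'K_m=PK_m\}$ form a basis of open
neighbourhoods of $P$.

Call $P$ {\em small\/} if $\Lie P$ contains no non-zero ideal of $\fa_\ell$.
The closure of a subgroup as in (ii) is small. To see this, let
$\fp\subset\fa$ be the Lie algebra of its Zariski closure. The largest ideal of
$\fa_\ell$ contained in $\fp\otimes\QQ_\ell$ is defined by rational linear
equations, so it comes from an ideal of $\fa$ contained in $\fp$, and this is
zero.

\smallskip
{\em Step 1: the small subgroups form a closed set.} Suppose that $\Lie P$
contains an ideal $\fn\ne0$, and write $\fa_\ell=\fn\oplus\fn'$ as a sum of
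ideals. Choose a basis $(e_i)$ of $\fn$ with $\exp(e_i)\in P\cap K_2$. Since
$\fn=[\fn,\fn]$, we can write $e_i=\sum_{j,k}c_{ijk}[e_j,e_k]$.

Let $P'K_m=PK_m$ with $m$ large. Then $P'$ has elements congruent to the
$\exp(e_i)$ modulo $\ell^m$. Their logarithms lie in $\Lie P'$ and are close to
the $e_i$. Taking linear combinations, we find elements $e_i+f_i\in\Lie P'$
with $f_i\in\fn'$, where $\eta=\max\|f_i\|$ tends to zero as $m\to\infty$,
uniformly in $P'$. Now $\Lie P'$ also contains
$$
\sum_{j,k}c_{ijk}[e_j+f_j,e_k+f_k]=e_i+\sum_{j,k}c_{ijk}[f_j,f_k].
$$
This replaces $\eta$ by at most $C\eta^2$, with $C$ independent of $P'$. If
$C\eta<1$ we may iterate and pass to the limit, and we get $e_i\in\Lie P'$. So
no subgroup in some neighbourhood of $P$ is small.

\smallskip
{\em Step 2: if $P$ is small and $g\in K\setminus\{1\}$, then the proportion of
points of $K/PK_m$ fixed by $g$ tends to zero as $m\to\infty$.} This proportion
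is the Haar measure of $\{k\,;\,k^{-1}gk\in PK_m\}$. It decreases to the
measure of
$$
\Sigma=\{k\in K\,;\,k^{-1}gk\in P\}.
$$
Locally $\Sigma$ is the common zero set of finitely many convergent power
series, and the zero set of a non-zero power series has measure zero. So if
$\Sigma$ has positive measure, it contains a coset $k_0K'$ of an open subgroup
$K'$. Let $P_0\subset P$ be the closed subgroup generated by the
$K'$-conjugates of $k_0^{-1}gk_0$. It is normalised by $K'\cap\Lambda$, which
has finite index in $\Lambda$. Hence $\Lie P_0$ is an ideal of $\fa_\ell$, and
it is zero because $P$ is small. Thus $P_0$ is finite, and $g=1$ by
(\ref{eqn_icc}). This is a contradiction.

\smallskip
For each small $P$ choose $m$ such that the proportion in Step~2 is at most
$\delta$ for all $g\in F$. By Step~1, finitely many of the corresponding
neighbourhoods, say those of $(P_j,m_j)$, cover the set of small subgroups. Put
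$\Lambda_j=\Lambda\cap P_jK_{m_j}$. Then (ii) holds, and (i) holds because
$\Lambda/\Lambda_j=K/P_jK_{m_j}$.
\end{proof}

The next lemma takes the place of the comparison between the Hirzebruch-Mumford
volumes of a modular variety and of its branch divisor. What matters is that
the constant does not depend on the cover.

\begin{lemma}\label{lem_count}
Let $\widetilde X$ be a smooth projective variety, $D_0$ a prime divisor and
$B$ a big $\QQ$-divisor on $\widetilde X$. There is a constant $\delta_0>0$
with the following property. Let $\pi\colon\ol T\to\widetilde X$ be a finite
surjective morphism from a normal variety, and let $R$ be a Cartier divisor
which is a union of connected components of the scheme $\pi^*D_0$. If
$\pi_*R=\nu D_0$ with $\nu\le\delta_0\deg\pi$, then $\pi^*B-R$ is big.
\end{lemma}
\begin{proof}
Let $n=\dim\widetilde X$. Choose $A$ such that $A$ and $A+D_0$ are very ample,
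and a positive integer $k$ such that $kB-A$ is big. It is enough to show that
$\pi^*A-kR$ is big. Since $R$ and $\pi^*D_0$ agree near $R$, there are exact
sequences
$$
0\to\cO_{\ol T}(m\pi^*A-(j+1)R)\to\cO_{\ol T}(m\pi^*A-jR)\to
\cO_R(\pi^*(mA-jD_0))\to0 .
$$
For $0\le j<km$ the divisor
$$
(k+1)mA-(mA-jD_0)=(km-j)A+j(A+D_0)
$$
is base point free. The pull-back of a general section vanishes at no
associated point of $R$, so the last sheaf in the sequence embeds in
$\cO_R((k+1)m\pi^*A)$. Summing over $j$ gives
\begin{align*}
h^0(m(\pi^*A-kR))&\ge h^0(m\pi^*A)-km\,h^0\bigl(\cO_R((k+1)m\pi^*A)\bigr)\\
&=\frac{m^n}{n!}\Bigl((\deg\pi)A^n-nk(k+1)^{n-1}\nu\,D_0\cdot A^{n-1}\Bigr)
+O(m^{n-1}).
\end{align*}
So any $\delta_0<A^n/\bigl(nk(k+1)^{n-1}D_0\cdot A^{n-1}\bigr)$ will do.
\end{proof}

\begin{proposition}\label{prop_boundary}
Let $\WW$ be an adjoint variation of maximal variation on $X$, with fibre
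$\fa$, and let $q$ be a positive integer. There is a proper closed subset
$X'\subset X$ with the following property. Let $Y\to X$ be a morphism from a
smooth variety whose image is not contained in $X'$. Suppose that the algebraic
monodromy group of $\WW$ on $Y$ contains no simple factor of $\Aut(\fa)^0$. Let
$\ol Y$ be a smooth projective compactification with simple normal crossing
boundary, and define $\cL$ and $E$ on $\ol Y$ by the pull-back of $\WW$. Then
$$
\cL-qE
$$
is $\QQ$-linearly equivalent to an effective divisor.
\end{proposition}
\begin{proof}
Let $\ol X$ be a smooth projective compactification of $X$ with simple normal
crossing boundary $D$. Its Griffiths bundle $\cL_X$ is big, so we can fix a
positive integer $M$ such that $B=\cL_X-\frac qMD$ is big.

We first construct a modification $\sigma\colon\widetilde X\to\ol X$ of the
boundary such that $\sigma^*D=\sum_{i=1}^rm_iD_i$ has simple normal crossing
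support and
\begin{equation}\label{eqn_corners}
m_i+m_j>M\quad\text{whenever }i\ne j\text{ and }D_i\cap D_j\ne\emptyset .
\end{equation}
If (\ref{eqn_corners}) fails, blow up a component of some $D_i\cap D_j$ for
which $m_i+m_j$ is minimal. The exceptional divisor has multiplicity $m_i+m_j$,
so every new intersection has a larger sum. The number of components of
intersections with the minimal sum therefore drops, and we reach
(\ref{eqn_corners}) in finitely many steps.

Let $\Lambda$ be the monodromy group of $\WW$, and let $u_i\in\Lambda$ be a
local monodromy around $D_i$. Choose $\delta_0$ so that Lemma~\ref{lem_count}
holds for each $D_i$ and the big divisor $\frac1{qr}\sigma^*B$. (If $r=0$ then
$E=0$ and the argument below works with any $\delta_0$.) Apply
Lemma~\ref{lem_groups} with
$$
F=\{u_i^e\,;\,1\le i\le r,\ 1\le e\le M\}\setminus\{1\},
\qquad\delta=\delta_0/M .
$$

Let $T\to X$ be the finite \'etale cover given by one of the groups
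$\Lambda_j$, and let $\pi\colon\ol T\to\widetilde X$ be the normalisation of
$\widetilde X$ in $T$. Distinct components of $\pi^{-1}(D_i)$ are disjoint.
Indeed, over a coordinate polydisc each connected component of $\ol T$ is a
quotient of a polydisc obtained by extracting roots of the boundary
coordinates, and there the preimage of $D_i$ is irreducible.

Let $R_i$ be the part of $\pi^*D_i$, with its multiplicities, formed by the
components whose ramification index $e$ satisfies $e\le M$ and $u_i^e\ne1$. It
is a union of connected components of $\pi^*D_i$. Its degree over $D_i$ is the
number of points of $\Lambda/\Lambda_j$ that lie in a cycle of $u_i$ of such a
length $e$. These points are fixed by $u_i^e\in F$, so there are at most
$M\delta\deg\pi=\delta_0\deg\pi$ of them. By Lemma~\ref{lem_count} each
$\frac1{qr}\pi^*\sigma^*B-R_i$ is big. Hence $\pi^*\sigma^*B-q\sum R_i$ is big,
and there is an effective $\QQ$-Cartier divisor $\Delta$ on $\ol T$ with
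\begin{equation}\label{eqn_decomposition}
\pi^*\sigma^*\cL_X\sim_\QQ\Delta+q\sum_iR_i+\frac qM\,\pi^*\sigma^*D .
\end{equation}
We define $X'$ to be the union of the sets $X\cap\pi(\Supp\Delta)$ for the
finitely many groups $\Lambda_j$.

Now let $Y$ be as in the statement. By Lemma~\ref{lem_groups}(ii) the map
$Y\to X$ lifts to a map $\varphi\colon Y\to T$ to one of the covers. We may
assume that $\varphi$ extends to a morphism $\ol Y\to\ol T$, since we can blow
up the boundary of $\ol Y$ and push the result forward. None of the three terms
on the right of (\ref{eqn_decomposition}) contains $\varphi(Y)$ in its support.
They therefore pull back to effective divisors, whose sum is $\QQ$-linearly
equivalent to $\cL$. We claim that each component $P$ of $E$ has multiplicity
at least $q$ in this sum.

Let $a_i$ be the multiplicity of $P$ in $\varphi^*\pi^*D_i$. If
$\sum m_ia_i\ge M$, the third term contributes at least $q$. Otherwise, by
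(\ref{eqn_corners}), at most one $a_i$ is non-zero. The monodromy around $P$ is
non-trivial, so exactly one is non-zero. For this $i$ we have $a_i<M$, and the
monodromy around $P$ is conjugate to $u_i^{a_i}$. A general point of $P$ maps
to a point of $D_i$ that lies on no other boundary component. Over such a point
$\pi$ is given by extracting an $e$-th root of the equation of $D_i$, where $e$
is the ramification index of the component of $\pi^{-1}(D_i)$ containing
$\varphi(P)$. It follows that $e$ divides $a_i$. Hence $e\le M$ and
$u_i^e\ne1$, so this component belongs to $R_i$. The second term then
contributes $qa_i\ge q$.
\end{proof}

If $Y$ is a variety over $S$ and $\ol Y$ is a smooth projective model of it, we
write $E_Y$ for the reduced sum of the prime divisors of $\ol Y$ around which
the monodromy of $\VV$ acts non-trivially on $\fh_Y$.

\begin{theorem}[Main theorem]\label{thm_main}
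Let $\VV$ be a variation on $S$ with monodromy group $\Gamma$, and let $t\ge0$
be an integer. There is a finite set $\cN$ of connected semisimple subgroups of
$H_S$, whose $\Gamma$-conjugates we call {\em exceptional}, such that the
following holds for every variety $Y$ over $S$.
\begin{itemize}
\item[{\rm(i)}] There is a dominant rational map $Y\dashrightarrow Y_0$ with
irreducible general fibre $\Phi$, such that $Y_0$ is a point or of general type
and $H_\Phi$ is an exceptional normal subgroup of $H_Y$.
\item[{\rm(ii)}] Suppose that $\dim Y>0$, that $\VV$ has maximal variation on
$Y$, and that $H_Y$ has no non-trivial exceptional normal subgroup. Then
$K_{\ol Y}-tE_Y$ is big on every smooth projective model $\ol Y$. In particular
$Y$ is of general type. Moreover no holomorphic map $\CC\to\ol Y$ has Zariski
dense image.
\end{itemize}
\end{theorem}
\begin{proof}
Let $Z\subset S$ be a closed subvariety. We shall find a proper closed subset
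$Z'\subset Z$ such that (i) and (ii) hold for all $Y$ that map into $Z$ but not
into $Z'$, provided that $\cN$ contains the finitely many connected normal
subgroups of $H_Z$. Applying this to $S$, then to the components of $S'$, and
so on, proves the theorem after finitely many steps.

Let $\fa$ be a non-zero ideal of $\fh_Z$. Let $Z_\fa$ be the finite \'etale
cover of the smooth locus of $Z$ defined by the stabiliser of $\fa$ in the
fundamental group. By (\ref{eqn_subhodge}), $\fa$ defines a subvariation of
$\End(\VV)$ on $Z_\fa$, and this variation is adjoint.
Lemma~\ref{lem_descent} gives an open set $U_\fa\subset Z_\fa$, a dominant
morphism $U_\fa\to X_\fa$ and an adjoint variation $\WW$ on $X_\fa$. Let $c$ be
the constant of Theorem~\ref{thm_arakelov} for the Hodge numbers of $\WW$.
Choose an integer
$$
q>(t+2)/c
$$
and let $X'_\fa$ be given by Proposition~\ref{prop_boundary}. We take for $Z'$
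the union of the singular locus of $Z$ with the closures of the images of
$Z_\fa\setminus U_\fa$ and of the preimage of $X'_\fa$, for the finitely many
ideals $\fa$.

Suppose that $Y$ maps into $Z$ but not into $Z'$. Shrink $Y$ so that it is
smooth and maps into $Z\setminus Z'$. We may then assume that
$\fh_Y\subset\fh_Z$. Let $\fn$ be the largest ideal of $\fh_Z$ contained in
$\fh_Y$, and let $\fa$ be the complementary ideal. Then
$$
\fh_Y=\fn\oplus(\fh_Y\cap\fa),
$$
and $\fh_Y\cap\fa$ contains no non-zero ideal of $\fa$. If $\fa=0$ then
$H_Y=H_Z$ is exceptional. In this case (i) holds with $Y_0$ a point, and the
hypotheses of (ii) cannot hold, by Theorem~\ref{thm_facts}(ii).

Assume that $\fa\ne0$. The monodromy of $Y$ preserves $\fh_Y$ and $\fh_Z$,
hence also $\fn$ and $\fa$. So $Y$ lifts to $Z_\fa$, and we obtain a morphism
$Y\to X_\fa\setminus X'_\fa$. After shrinking we can factor it as
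$Y\to Y_0\to X_\fa$, where $Y_0$ is smooth, the first map is smooth and a
topological fibre bundle with connected fibre $\Phi$, and the second map is
quasi-finite. The image of $\pi_1(\Phi)$ is normal in $\pi_1(Y)$ and acts
trivially on $\fa$. Hence $\fh_\Phi$ is an ideal of $\fh_Y$ contained in $\fn$.
It is then an ideal of $\fh_Z$, so $H_\Phi$ is exceptional.

Since $\pi_1(Y)\to\pi_1(Y_0)$ is surjective, the algebraic monodromy group of
$\WW$ on $Y_0$ has Lie algebra $\fh_Y\cap\fa$. Thus
Proposition~\ref{prop_boundary} applies to $Y_0$. Suppose that $\dim Y_0>0$.
The period map of $\WW$ on $Y_0$ has finite fibres, so
Theorem~\ref{thm_arakelov} applies as well. On any smooth projective
compactification $\ol Y_0$ with simple normal crossing boundary we have
\begin{equation}\label{eqn_big}
K_{\ol Y_0}-tE=\bigl(K_{\ol Y_0}+E-c\cL\bigr)+\frac{t+1}q\,(\cL-qE)
+\Bigl(c-\frac{t+1}q\Bigr)\cL .
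\end{equation}
The first two terms are pseudo-effective and the third is big. Hence
$K_{\ol Y_0}-tE$ is big, and so is $K_{\ol Y_0}$. This proves (i).

Under the hypotheses of (ii) both $\fn$ and $H_\Phi$ are trivial. The period
map of $\VV$ is then constant on $\Phi$, so $\Phi$ is a point and $Y$ is
birational to $Y_0$. Also $\fh_Y\subset\fa$, so $E_Y\le E$ and
$K_{\ol Y_0}-tE_Y$ is big. After shrinking $Y_0$ we may choose $\ol Y_0$ to
dominate the given model $\ol Y$. Pushing forward shows that $K_{\ol Y}-tE_Y$
is big.

For the last assertion we argue as in \cite{Na}. A Zariski dense entire curve
in $\ol Y$ lifts to a map $f\colon\CC\to\ol Y_0$. Choose a non-zero section $s$
of some multiple $m\cL$ that vanishes to order at least $mq$ along $E$. Its
Hodge norm is bounded. On $\CC\setminus f^{-1}(E)$ put
$$
\theta=\|s\circ f\|^{4/(mq)}f^*\omega=\mu\,i\,dz\wedge d\bar z .
$$
This is not identically zero, because $f$ is Zariski dense. Near a point of
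$f^{-1}(E)$, with local coordinate $z$, the first factor is $O(|z|^3)$, and
$f^*\omega$ is bounded by a multiple of the Poincar\'e metric. So $\mu$ extends
continuously by zero. By Theorem~\ref{thm_arakelov}(ii),
$$
dd^c\log\mu\ge(c-2/q)f^*\omega\ge c'\theta
$$
wherever $\mu>0$, for some $c'>0$. By the Ahlfors-Schwarz lemma $\CC$ carries
no such pseudo-metric.
\end{proof}

\noindent{\bf Remark.} If $Y$ dominates no positive-dimensional variety of
general type, then $Y_0$ is a point and $H_Y$ is itself exceptional. So up to
conjugation by $\Gamma$ only finitely many groups $H_Y$ occur for such $Y$.
This applies when $Y$ is rationally connected or has Kodaira dimension zero.

\section{Applications}\label{sec_applications}

To apply Theorem~\ref{thm_main} we need ways of excluding exceptional normal
subgroups. We give two, and then turn to particular moduli spaces.

\subsection{The Hodge locus}\label{subsec_hodge}

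The {\em Hodge locus\/} $\HL(S,\VV)$ is the set of points of $S$ at which some
tensor is a Hodge class without being one at all nearby points. By
Theorem~\ref{thm_facts}(iv) it is a countable union of proper closed
subvarieties. Its {\em components\/} are the maximal closed subvarieties of $S$
that it contains.

\begin{theorem}\label{thm_hodge}
Suppose that $H_S$ is $\QQ$-simple and that the period map of $\VV$ has
discrete fibres. Then there is a proper Zariski closed subset $Z\subset S$ such
that every positive-dimensional subvariety $Y\subset\HL(S,\VV)$ with
$Y\not\subset Z$ is of general type, and no compactification of $Y$ contains a
non-constant entire curve that meets $Y\setminus Z$. All but finitely many
positive-dimensional components of $\HL(S,\VV)$ are of general type.
\end{theorem}
\begin{proof}
Take $\cN$ from Theorem~\ref{thm_main} with $t=0$. For $N\in\cN$ different from
$1$ and $H_S$, let $Z_N$ be the set of points at which some parallel transport
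of $\Lie N$ is a Hodge substructure of $\End(V_\QQ)$. This condition says that
the transport of a generator of $\bigwedge^{\dim N}\Lie N$ is a Hodge class, so
$Z_N$ is Zariski closed. At a point outside the Hodge locus the Mumford-Tate
group contains $H_S$. If such a point were in $Z_N$, then $N$ would be normal
in $H_S$, which is impossible. Hence the finite union $Z=\bigcup Z_N$ is a
closed subset of $S$ contained in $\HL(S,\VV)$.

Let $Y\subset\HL(S,\VV)$ be a subvariety. At a very general point of $Y$ there
is an integral tensor $\tau$ that remains a Hodge class along $Y$ but not along
$S$. The polarisation is definite on Hodge classes, so the orbit of $\tau$
under the monodromy of $Y$ is finite, and $H_Y$ fixes $\tau$. By
Theorem~\ref{thm_facts}(ii), applied on a finite cover of $S$, the group $H_S$
does not fix $\tau$. Thus $H_Y\ne H_S$. If $H_Y$ has a non-trivial exceptional
normal subgroup, then (\ref{eqn_subhodge}) shows that $Y\subset Z$. So
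Theorem~\ref{thm_main}(ii) applies to every positive-dimensional
$Y\not\subset Z$. It applies in the same way to the Zariski closure of an
entire curve that meets $Y\setminus Z$.

Finally, a component of $\HL(S,\VV)$ contained in $Z$ is one of the finitely
many irreducible components of $Z$.
\end{proof}

\subsection{Large discriminant}\label{subsec_disc}

Now let $(S,\VV)$ be arbitrary. For a variety $Y$ over $S$ we call
$$
T_Y=V_\ZZ\cap\fh_YV_\QQ
$$
the {\em moving lattice\/} of $Y$. By (\ref{eqn_subhodge}) it is a Hodge
substructure, so the polarisation is non-degenerate on it.

\begin{corollary}\label{cor_disc}
For each $t\ge0$ there is a constant $C=C(S,\VV,t)$ with the following
property. Suppose that $\dim Y>0$, that $\VV$ has maximal variation on $Y$, and
that $T_Y\otimes\QQ$ is an irreducible Hodge structure at a very general point
of $Y$. If $|\det T_Y|>C$, then $K_{\ol Y}-tE_Y$ is big and $Y$ is of general
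type.
\end{corollary}
\begin{proof}
Let $C$ be the maximum of $|\det(V_\ZZ\cap(\Lie N)V_\QQ)|$ for $N\in\cN$. This
number does not change when $N$ is conjugated by $\Gamma$. If $N\ne1$ is a
connected normal subgroup of $H_Y$, then $(\Lie N)V_\QQ$ is a non-zero Hodge
substructure of $T_Y\otimes\QQ$, so the two are equal. Hence $N$ is not
exceptional if $|\det T_Y|>C$.
\end{proof}

\subsection{Surfaces in $\PP^3$ and Jacobians}\label{subsec_NL}

For $d\ge4$ let $S_d$ be the moduli space of smooth surfaces of degree $d$ in
$\PP^3$ with no non-trivial projective automorphism. The Noether-Lefschetz
locus in $S_d$ consists of the surfaces of Picard number at least two. Its
components have codimension at most $\binom{d-1}3$, and so dimension at least
$2d^2-14$. Their union is Zariski dense by Ciliberto, Harris and Miranda
\cite{CHM}.

\begin{theorem}\label{thm_NL}
Let $d\ge4$.
\begin{itemize}
\item[{\rm(i)}] There is a dense Zariski open subset of $S_d$ such that every
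component of the Noether-Lefschetz locus that meets it is of general type. The
same holds for every positive-dimensional subvariety of the Noether-Lefschetz
locus that meets it.
\item[{\rm(ii)}] Among the components whose very general surface has
irreducible rational transcendental Hodge structure, all but finitely many are
of general type.
\end{itemize}
\end{theorem}
\begin{proof}
The primitive cohomology defines a variation on the smooth variety $S_d$. Its
period map is an immersion, by the infinitesimal Torelli theorem of Griffiths.
Its algebraic monodromy group is the full special orthogonal group (see
\cite{Be}), which is simple. So (i) follows from Theorem~\ref{thm_hodge}.

Let $Y$ be a component as in (ii) that is not of general type. The group $H_Y$
fixes the Hodge classes at a very general point of $Y$. Hence the non-zero
lattice $T_Y$ lies in the transcendental lattice, and by irreducibility it is
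the transcendental lattice. By Corollary~\ref{cor_disc} its determinant is
bounded. Its orthogonal complement in the primitive cohomology is then a
non-zero definite lattice of bounded determinant, so it contains a non-zero
class of bounded norm. The surfaces with such a Hodge class form a Zariski
closed subset of $S_d$, by Theorem~\ref{thm_facts}(iv). This subset lies in the
Noether-Lefschetz locus, so $Y$ is one of its finitely many components.
\end{proof}

In particular the unirational components are not Zariski dense. Part (i) has
the same shape as the theorem of Baldi, Klingler and Ullmo \cite{BKU2} that the
components of less than the expected codimension are not Zariski dense.

Theorem~\ref{thm_hodge} also applies to the locus of curves without
automorphisms in $\cM_g$, for $g\ge3$, where the monodromy group is the
symplectic group. Thus there is a proper closed subset of $\cM_g$ which
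contains every positive-dimensional subvariety that is not of general type and
whose Jacobians all have endomorphism ring larger than $\ZZ$. The loci of
covers of elliptic curves, whose union is dense by Colombo and Pirola
\cite{CP}, are therefore of general type unless they lie in this subset.

\subsection{Orthogonal modular varieties}\label{subsec_orth}

Let $L$ be an even lattice of signature $(2,n)$ with $n\ge3$, and let $\cD_L$
be the associated domain of type IV. The stable orthogonal group $\Ost(L)$
consists of the isometries that preserve $\cD_L$ and act trivially on
$L^\vee/L$. For a smooth projective model $\ol Y$ of
$\cF_L=\Ost(L)\backslash\cD_L$ we put
$$
\vol(K_{\cF_L})=\limsup_{m\to\infty}\frac{n!}{m^n}\,h^0(\ol Y,mK_{\ol Y}).
$$
This is a birational invariant, and it is positive exactly when $\cF_L$ is of
general type. We normalise the Hirzebruch-Mumford volume as in \cite{GHS1}. If
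$-\id\notin\Ost(L)$, then Hirzebruch-Mumford proportionality, in the form
proved there, says that for every character $\chi$ of finite order
\begin{equation}\label{eqn_HM}
\dim M_k(\Ost(L),\chi)=\frac2{n!}\vol_{HM}(\Ost(L))\,k^n+O(k^{n-1}).
\end{equation}

\begin{theorem}\label{thm_orth}
Fix $n\ge3$ and $0<\varepsilon<1$. For all but finitely many even lattices $L$
of signature $(2,n)$ the variety $\cF_L$ is of general type, and
$$
1-\varepsilon\le\frac{\vol(K_{\cF_L})}{2\,n^n\vol_{HM}(\Ost(L))}\le1 .
$$
\end{theorem}
\begin{proof}
There are only finitely many lattices of given rank and bounded determinant. So
we may assume that $|\det L|>2^{n+2}$, and then $-\id\notin\Ost(L)$.

We first make all the $\cF_L$ into varieties over a single base. Fix an even
unimodular lattice $L_0$ of signature $(2,8k+2)$ and rank greater than $2n+4$.
By Nikulin \cite[\S1.12]{Ni} each $L$ embeds primitively in $L_0$, and we may
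arrange that $\cD_L\subset\cD_{L_0}$. Extending by the identity on $L^\perp$
makes $\Ost(L)$ a subgroup of $\Gamma=\Orth^+(L_0)$. Let $\Gamma_1$ be a neat
normal subgroup of finite index in $\Gamma$. Let $W$ be a faithful complex
representation of $\Gamma/\Gamma_1$, and let $W^\circ\subset W$ be the open set
where the action is free. Then
$$
S=\Gamma\backslash(\cD_{L_0}\times W^\circ)
$$
is a smooth variety, and it carries a variation with fibre $L_0$.

The finite group $G=\Ost(L)/(\Ost(L)\cap\Gamma_1)$ acts faithfully on the
smooth variety $Y_1=(\Ost(L)\cap\Gamma_1)\backslash\cD_L$. Choose $y\in Y_1$
with trivial stabiliser, a point $w\in W^\circ$, and a rational map
$Y_1\dashrightarrow W$ that takes $gy$ to $gw$ for all $g\in G$. Averaging over
$G$ gives an equivariant rational map $Y_1\dashrightarrow W^\circ$. Together
with the morphism $Y_1\to\Gamma_1\backslash\cD_{L_0}$, it induces a rational
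map from $Y=\cF_L$ to $S$.

The variation has maximal variation on $Y$, and $H_Y=\SO(L\otimes\QQ)$ by the
Borel density theorem. Hence $T_Y=L$, which is an irreducible Hodge structure
at a very general point. Fix $t\ge1$ with $(1+1/t)^{-n}\ge1-\varepsilon$. By
Corollary~\ref{cor_disc}, $K_{\ol Y}-tE_Y$ is big as soon as $|\det L|$ is
large enough. Then $Y$ is of general type, and
\begin{equation}\label{eqn_vols}
\vol(K_{\ol Y}+E_Y)\le(1+1/t)^n\vol(K_{\ol Y}).
\end{equation}

Modular forms of weight $nm$ and character $\det^m$ are the same thing as
$\Ost(L)$-invariant holomorphic $m$-canonical forms on $\cD_L$. We claim that
\begin{equation}\label{eqn_sandwich}
H^0(\ol Y,mK_{\ol Y})\subset M_{nm}(\Ost(L),\det{}^m)\subset
H^0(\ol Y,m(K_{\ol Y}+E_Y)).
\end{equation}
The first inclusion is given by pulling back to $Y_1$. For the second, recall
from \cite{Mu} that such a modular form gives a logarithmic $m$-canonical form
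on a smooth toroidal compactification of $Y_1$. It therefore has a pole of
order at most $m$ along every divisor of every model of $Y_1$. By the
ramification formula the same is true on $\ol Y$. Now let $P$ be a prime
divisor of $\ol Y$ not contained in $E_Y$. The monodromy around $P$ centralises
$\SO(L\otimes\QQ)$, so it is $\pm\id$ on $L$, and hence trivial. Near a general
point of $P$ the period map therefore extends to a holomorphic map to $\cD_L$.
Our form is the pull-back of a holomorphic form by this map, so it has no pole
along $P$. This proves (\ref{eqn_sandwich}).

By (\ref{eqn_HM}) and (\ref{eqn_sandwich}),
$$
\vol(K_{\ol Y})\le2\,n^n\vol_{HM}(\Ost(L))\le\vol(K_{\ol Y}+E_Y),
$$
and (\ref{eqn_vols}) completes the proof.
\end{proof}

For $n\ge9$ the general type statement is due to Ma \cite{Ma}, whose proof also
bounds $n$. For $n=3$ and $L=2U\oplus\langle-2d\rangle$ the variety $\cF_L$ is a
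finite quotient of the moduli space of $(1,d)$-polarised abelian surfaces (see
\cite{GHS1}). That moduli space is therefore of general type for all
sufficiently large $d$. For prime $d\ge37$ this is a theorem of Erdenberger
\cite{Er}.

Finally, take $L=2U\oplus2E_8(-1)\oplus\langle-2d\rangle$. Inserting the value
of the Hirzebruch-Mumford volume computed in \cite{GHS1}, we obtain the growth
of the canonical volume of the moduli space of polarised K3 surfaces:
$$
\vol(K_{\cF_{2d}})\sim\frac{19^{19}}{2^{9}}\cdot
\frac{|B_2B_4\cdots B_{20}|}{20!!}\cdot d^{10}\prod_{p|d}(1+p^{-10})
\qquad\text{as }d\to\infty,
$$
where the $B_{2k}$ are the Bernoulli numbers and $20!!=2\cdot4\cdots20$.

\end{document}
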